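\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\St}{\mathsf S}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.\smallskip}

\title[Collision of bubbles for critical wave maps]{Collision of several bubbles at a singular point for the critical Wave Map problem}
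\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth wave maps from $\RR^{2+1}$ to $\Sp$ which become singular at one point through the collision of any number of concentrating harmonic maps of degree $\pm1$. The velocities of the bubbles are arbitrary and distinct, and their scales and phases are prescribed. As a consequence, the rest mass focused at a singularity is not quantized: it takes every value larger than $8\pi$.
\end{abstract}

\maketitle

\section{Introduction}

We study how singularities form, in the absence of symmetry, for wave maps $u:\RR^{2+1}\to\Sp\subset\RR^3$:
\be\label{WM}
\Box u+\langle\pa u,\pa u\rangle u=0,\qquad \Box=\pa_t^2-\Delta,\qquad \langle\pa u,\pa v\rangle=\pa_tu\cdot\pa_tv-\nabla u\cdot\nabla v .
\ee
The flow conserves the energy and the momentum
$$
E(u)=\frac12\int_{\RR^2}\left(|\pa_tu|^2+|\nabla u|^2\right),\qquad P(u)=-\int_{\RR^2}\pa_tu\cdot\nabla u,
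$$
and both are scale invariant. The static solutions of finite energy are the rational functions of $z=x^1+ix^2$ or of $\bar z$, \cite{BP}. Let
$$
\St(w)=\frac{(2\,{\rm Re}\,w,\ 2\,{\rm Im}\,w,\ 1-|w|^2)}{1+|w|^2},\qquad p=\St(0),
$$
be the inverse stereographic projection. Up to translations and reflections of the plane, the ground states which tend to $p$ at infinity are the maps $\St(\beta/z)$, $\beta\in\CC^*$. They have energy $4\pi$, scale $|\beta|$ and phase $\arg\beta$. Their Lorentz transforms are travelling waves.

\medskip

A singularity can only form through the concentration of a harmonic map. This was proved by Struwe \cite{Str} in the equivariant class and by Sterbenz and Tataru \cite{ST} in general. Grinis \cite{Gr} then described the interior of the light cone of a singular point. Along a sequence of times, the energy concentrates on {\it finitely many time-like lines} through that point, and it is carried there by travelling harmonic maps. When the energy is close to $4\pi$ there is one line and one bubble, by the work of Duyckaerts, Jia, Kenig and Merle \cite{DJKM}. In the equivariant class, where the only possible line is the axis, the full soliton resolution is known, \cite{DKMM}, \cite{JL}.

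The first singular solutions are due to Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RS}, and Rapha\"el and Rodnianski \cite{RR}. The last paper describes a stable regime in each equivariance class, and shows that the focused energy is exactly that of the harmonic map. Further one bubble regimes were found in \cite{JLR}, \cite{Je}. Krieger, Miao and Schlag \cite{KMS} proved that some of the solutions of \cite{KST} survive perturbations which break the symmetry. More recently, towers of concentric bubbles were constructed in equivariance class two by Jendrej and Krieger \cite{JK} and by Krieger and Palacios \cite{KP}.

In all these examples the energy concentrates along a {\it single} line. To our knowledge it was not known whether more than one line can occur in the theorem of Grinis, that is, whether bubbles with different velocities can meet at a singularity. The closest result concerns another equation. For the energy critical wave equation on $\RR^{3+1}$, Kadar \cite{Ka} constructed several solitons which shrink at a polynomial rate and reach one point along different lines. His solutions have finite regularity in general, and are smooth when the velocities, sizes and signs are tuned.

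\subsection{Statement of the result}

We show that {\it every} finite set of time-like lines occurs for \eqref{WM}, with $\mathcal C^\infty$ data. It is convenient to place the singularity at the origin and to reach it as $t\downarrow0$. Reversing time gives a blow up in the future.

Let $\ell_1,\dots,\ell_J$ be distinct points of the open unit disc, and set
$$
\gamma_j=(1-|\ell_j|^2)^{-\frac12},\qquad L_j=\{x=\ell_jt\},\qquad t_j=\gamma_j(t-\ell_j\cdot x).
$$
Complete $t_j$ to Lorentz coordinates $(t_j,x_j)$ in which $L_j=\{x_j=0\}$. Either orientation of the $x_j$ plane is allowed. With $z_j=x_j^1+ix_j^2$, the map
$$
Q_{j,\beta}=\St(\beta/z_j),\qquad \beta\in\CC^*,
$$
solves \eqref{WM}. It has energy $4\pi\gamma_j$ and momentum $4\pi\gamma_j\ell_j$. Its degree is $1$ or $-1$, depending on the orientation chosen.

Let $\beta_1,\dots,\beta_J$ be smooth $\CC^*$ valued functions of small $t>0$. We assume that for some $\nu>1$, some $0<c_1\le c_2$ and all $k\geq1$,
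\be\label{rates}
c_1|\log t|^\nu\le-\log|\beta_j(t)|\le c_2|\log t|^\nu,\qquad |\beta_j^{(k)}(t)|\le C_k\left(\frac{|\log t|^{\nu-1}}{t}\right)^k|\beta_j(t)|.
\ee

\begin{theorem}[Collision of $J$ bubbles]\label{main}
Let $J\geq 1$, and let the frames $(t_j,x_j)$ and the functions $\beta_j$ be as above. For every small $T>0$ there is a solution $u\in\mathcal C^\infty((0,T]\times\RR^2)$ of \eqref{WM}, equal to $p$ for $|x|\geq3T$, with the following properties.

\noindent{\em (i) Description of the singularity}: There is a map $u^*\in\mathcal C^\infty([0,T]\times\RR^2;\Sp)$ such that $u=u^*$ for $|x|\geq t$ and, with $\pa=(\pa_t,\nabla)$,
\be\label{resolution}
\lim_{t\to0}\Big\|\pa u(t)-\sum_{j=1}^J(\pa Q_{j,\beta})(t)\big|_{\beta=\beta_j(t/\gamma_j)}-\pa u^*(0)\Big\|_{L^2(\RR^2)}=0 .
\ee

\noindent{\em (ii) Focused energy and momentum}: As $t\to0$, the energy and the momentum contained in the disc $|x|\le t$ tend to
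\be\label{focus}
4\pi\sum_{j=1}^J\gamma_j\qquad\mbox{and}\qquad 4\pi\sum_{j=1}^J\gamma_j\ell_j .
\ee
Moreover $E(u)=4\pi\sum_j\gamma_j+E(u^*)|_{t=0}$, and the last term tends to zero with $T$.
\end{theorem}

Call $(E_0^2-|P_0|^2)^{1/2}$ the rest mass of a pair $(E_0,P_0)$. A single travelling harmonic map has rest mass in $4\pi\mathbb N$, and so does a tower of them.

\begin{corollary}[The focused mass is not quantized]\label{cor}
Let $E_0>0$ and $P_0\in\RR^2$ satisfy $E_0^2-|P_0|^2>(8\pi)^2$. There are smooth data, constant outside a compact set, whose solution blows up at exactly one point and focuses there the energy $E_0$ and the momentum $P_0$.
\end{corollary}

\noindent{\it Comments on the result}

\smallskip

{\it 1. No balancing condition}: The velocities, orientations, scales and phases are independent of each other. The bubbles do interact strongly, since their tails decay only like $|x|^{-1}$. This interaction is cancelled by a small smooth incoming wave.

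\smallskip

{\it 2. Scales and phases}: One may take $\beta_j=\exp(-\kappa_j|\log t|^\nu)$ with any complex $\kappa_j$ of positive real part. If $\kappa_j$ is not real, the $j$th bubble turns infinitely many times before the collision.

\smallskip

{\it 3. Topology}: The degree of $u(t)$ is the sum of the degrees of the bubbles. Two slow bubbles of opposite degrees give homotopically trivial data of energy arbitrarily close to $8\pi$. All but an arbitrarily small part of this energy disappears into one point.

\smallskip

{\it 4. What is not proved}: The incoming wave is chosen very precisely, and we make no claim of stability. We do not treat several bubbles on the same line, or bubbles of higher degree. The latter should require another regime: Jendrej, Yin and Zhao \cite{JYZ} proved that in equivariance classes $k\geq2$ the regular part of a singular solution is never smooth.

\subsection{Functional spaces and notations}\label{notations}

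All statements are meant for small $t>0$. Constants may depend on the $\ell_j$, on the $\beta_j$ and on the number of derivatives taken. We fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let
$$
\la(t)=\exp(-c_1|\log t|^\nu),\qquad \tau=\frac{\la}{\la'}=\frac{t}{c_1\nu|\log t|^{\nu-1}} .
$$
Then $\tau=o(t)$, $\tau'=o(1)$, and \eqref{rates} reads
\be\label{beta}
\la^{c_2/c_1}\le|\beta_j|\le\la,\qquad|\beta_j^{(k)}|\lesssim\tau^{-k}|\beta_j| .
\ee
We write $f=O(\la^{a-})$, or $|f|\lesssim\la^{a-}$, if $|f|\le C_\eta\la^{a-\eta}$ for every $\eta>0$. The quantities $t^{-1}$, $\tau^{-1}$ and $|\log\la|$ are $O(\la^{0-})$. For fixed $c>0$ and $0<\theta<1$,
\be\label{dil}
\la(ct)=\la(t)^{1+o(1)},\qquad\tau(ct)\sim\tau(t),\qquad\la(\theta t)=o(\la(t)).
\ee
Here $\sim$ means that the ratio is bounded above and below.

Fix $0<\kappa<\frac12$ with $(1+4\kappa)|\ell_j|<1$ for all $j$. We use the cones
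$$
\cK_i=\{t>0,\ |x|\le(1+i\kappa)t\},\qquad\cC_j(\delta)=\{t_j>0,\ |z_j|\le\delta t_j\}.
$$
On $\cK_4$ we have $t_j\sim t$. By \eqref{dil}, a bound $O(\la^{a-})$ then has the same meaning whether $\la$ is evaluated at $t$ or at $t_j$. We fix $\delta$ so small that the cones $\cC_j(4\delta)$ are disjoint, lie in $\{|x|\le(1-\kappa)t\}$, and lie in the neighborhoods given by Lemma \ref{time} below. Set
$$
\chi_j=\chi\Big(\frac{|z_j|}{\delta t_j}\Big),\qquad\chi_0=1-\sum_{j=1}^J\chi_j,\qquad\rho_j=\left(|z_j|^2+|\beta_j(t_j)|^2\right)^{\frac12},
$$
where $\chi_j=0$ for $t_j\le0$. We let $\rho=\rho_j$ on $\cC_j(2\delta)$ and $\rho=t$ elsewhere.

A smooth function $f$, defined for small $t>0$ and supported in $\cK_4$, belongs to the class $S^a_c$ if for all $k$ and $\alpha$
\be\label{class}
\begin{split}
&|\pa_{t_j}^k\pa_{x_j}^\alpha f|\lesssim\la^{a-}\rho^{\,c-|\alpha|}\quad\mbox{on }\cC_j(2\delta),\ \ 1\le j\le J,\\
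&|\pa^\alpha f|\lesssim\la^{a-}\quad\mbox{outside }\textstyle\bigcup_j\cC_j(\delta).
\end{split}
\ee
The two conditions agree where both apply. We have
$$
S^a_c\,S^{a'}_{c'}\subset S^{a+a'}_{c+c'},\qquad\pa S^a_c\subset S^a_{c-1},\qquad S^a_c\subset S^{a'}_{c'}\ \mbox{ if }a'\le a,\ c'\le c .
$$
A function is {\it flat} if each of its derivatives is $O(\la^K)$ for all $K$. By \eqref{beta}, the elements of $\bigcap_aS^a_c$ are flat.

\subsection{Strategy of the proof}

Two ideas of \cite{RR} drive the proof. The first is to correct the concentrating profile by repeated inversion of the linearized Hamiltonian, and to read the growing tails of the correctors as radiation. The second, which goes back to \cite{RS}, is to base the energy estimate on the Bogomol'nyi factorization $H=A^*A$.

\medskip

\noindent{\bf Step 1} The profile near each line.

In the rest frame of $L_j$ we invert $H$ as a product of two Cauchy--Riemann operators. We allow the solution to grow like $\rho^{5/2}$. This is fast enough for all solvability conditions to disappear, so that no parameter has to be modulated. The first corrector must be smaller than this, and we compute it explicitly.

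\medskip

\noindent{\bf Step 2} Shielding.

The tails of the correctors are sources for the free wave equation in the rest of the cone. The wave emitted by one bubble would change the dynamics of all the others. We add a finite sum of plane waves so that the total field is $O(\rho^3)$ near {\it every} line. This leads to a system of functional equations with dilations, which is solvable because the velocities are distinct. Each round of Steps 1 and 2 gains a factor $\la^{1/2}$, and we obtain an approximate solution with a flat error.

That radiation can dictate the scale of a degree one bubble is the point of view of \cite{JLR} and \cite{Pi}. Alternating inner and outer corrections are used in \cite{KST}, \cite{DPW}. Formal solutions of infinite order, corrected afterwards by robust energy estimates, appear in \cite{Hi}, \cite{Ka}.

\medskip

\noindent{\bf Step 3} The energy estimate.

The linearized operator has a potential of size $|\beta_j|^{-2}$, but we can only afford a growth rate $C/\tau$. The operator $A$ commutes exactly with a modified time derivative, and this gives the required rate near each line. The $J$ local estimates are glued on space-like surfaces which coincide near each line with its own rest frame. The total loss is a fixed power of $\la$, which a flat error absorbs. The exact solution is then obtained by compactness from the singular time, as in \cite{Me}, \cite{MM}.

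\medskip

Section \ref{sec:ground} collects the properties of one bubble. The approximate solution is built in section \ref{sec:approx}, and the energy estimates are proved in section \ref{sec:energy}. Section \ref{sec:proof} contains the bootstrap argument and the proofs of Theorem \ref{main} and Corollary \ref{cor}. Two linear lemmas are proved in the appendices. We use without proof only interior elliptic estimates, Sobolev embeddings and the classical local theory of semilinear wave equations, for which see \cite{So}.

\section{The ground state and its linearized Hamiltonian}\label{sec:ground}

\subsection{The equation for a perturbation}

Let $q$ be a smooth map into $\Sp$. A {\it section} is an $\RR^3$ valued function $v$ with $v\cdot q=0$. Let $\Pi$ be the orthogonal projection on $q^\perp$ and let $D_\alpha=\Pi\pa_\alpha$. The curvature $[D_\alpha,D_{\alpha'}]$ is $O(|\pa q|^2)$. Indices are raised with ${\rm diag}(1,-1,-1)$.

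For a section with $|v|<1$ we set
\be\label{defu}
u=v+nq,\qquad n=\sqrt{1-|v|^2}.
\ee
The left hand side of \eqref{WM} is orthogonal to $u$, and $u\cdot q>0$. Hence it vanishes if and only if its projection $\cW(v)$ on $q^\perp$ does. From $\pa v=Dv-(v\cdot\pa q)q$ we compute
\be\label{defW}
\cW(v)=f_0+\cL v+\cB(v),\qquad f_0=D^\alpha\pa_\alpha q,
\ee
where
\begin{align*}
\cL v&=D^\alpha D_\alpha v+\langle\pa q,\pa q\rangle v-(v\cdot\pa^\alpha q)\pa_\alpha q,\\
\cB(v)&=(n-1)f_0+2\pa^\alpha n\,\pa_\alpha q+\big(\langle\pa u,\pa u\rangle-\langle\pa q,\pa q\rangle\big)v .
\end{align*}
We have $\pa n=-v\cdot Dv/n$ and $\pa u=Dv+n\pa q+(\pa n-v\cdot\pa q)q$. Thus $\cB(v)$ is a finite sum of terms of the schematic form
\be\label{schem}
v^2f_0,\qquad v^2(\pa q)^2,\qquad v\,Dv\,\pa q,\qquad v\,(Dv)^2,
\ee
with coefficients which are smooth functions of $v$.

\subsection{Factorization}

In the rest of this section we work in one rest frame and drop the index $j$. Thus
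$$
q=\St(\beta(t)/z),\qquad\rho^2=|z|^2+|\beta|^2,\qquad|\nabla q|^2=\frac{8|\beta|^2}{\rho^4},
$$
and $\|\cdot\|$ is the norm of $L^2(dx)$. The conformal chart $\St$ makes each tangent plane a complex line. In this chart the metric is $4|dw|^2/(1+|w|^2)^2$, and the connection is $D\pa_w=-2\bar w\,dw\,(1+|w|^2)^{-1}\pa_w$.

Consider the section $\sigma=z^{-2}\pa_w$. It equals $-\beta^{-2}\pa_{\tilde w}$ in the chart $\tilde w=1/w$, so it is smooth and nowhere zero. Substituting $w=\beta/z$ gives
\be\label{sigma}
|\sigma|=\frac2{\rho^2},\qquad D\sigma=-\frac{2(\bar z\,dz+\bar\beta\,d\beta)}{\rho^2}\,\sigma .
\ee
The maps $q-p$ and $\beta^2\sigma$ are symbols in $z/\beta$, of orders $-1$ and $-2$. Hence by \eqref{beta},
\be\label{symbols}
|\pa_t^k\pa_x^\alpha(q-p)|\lesssim\tau^{-k}|\beta|\rho^{-1-|\alpha|},\qquad|\pa_t^k\pa_x^\alpha\sigma|+|\pa_t^k\pa_x^\alpha(i\sigma)|\lesssim\tau^{-k}\rho^{-2-|\alpha|}.
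\ee

Write a section as $v=\hat v\sigma$ with $\hat v$ complex valued, and let $D_{\bar z}=\frac12(D_1+iD_2)$, $D_z=\frac12(D_1-iD_2)$. By \eqref{sigma},
\be\label{Dhat}
D_{\bar z}v=(\pa_{\bar z}\hat v)\sigma,\qquad D_zv=\rho^4\pa_z(\rho^{-4}\hat v)\sigma,\qquad(D_t+\mu)v=(\pa_t\hat v)\sigma,
\ee
where
\be\label{mu}
\mu=\frac{2\bar\beta\dot\beta}{\rho^2},\qquad|\mu|\lesssim\tau^{-1},\qquad|\pa_t\mu|\lesssim\tau^{-2}.
\ee
Since $q(t,\cdot)$ is conformal,
$$
\cL=D_t^2+H+V,\qquad H=-D_1^2-D_2^2-\frac{4|\beta|^2}{\rho^4},\qquad Vv=|\pa_tq|^2v-(v\cdot\pa_tq)\pa_tq,
$$
and $|V|\lesssim\tau^{-2}$. From \eqref{Dhat} we get $[D_z,D_{\bar z}]=2|\beta|^2\rho^{-4}$. This gives the first of the two identities
\be\label{factor}
H=A^*A,\qquad[D_t+\mu,A]=0,\qquad\mbox{where }A=2D_{\bar z},\quad A^*=-2D_z .
\ee
The second one is simply $[\pa_t,\pa_{\bar z}]=0$.

\begin{lemma}[Energy estimate near one bubble]\label{one}
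Let $\psi$ be a smooth section supported in $|x|\le t$. Set $\omega=\min(\rho/\tau,1)$ and
$$
\cE_\beta(\psi)=\|(D_t+\mu)\psi\|^2+\|A\psi\|^2+\tau^{-2}\|\psi\|^2 .
$$
Then, with $D\psi$ the full space-time gradient,
\be\label{oneest}
\|\omega D\psi\|^2\lesssim\cE_\beta(\psi),\qquad\frac d{dt}\cE_\beta(\psi)\lesssim\tau^{-1}\cE_\beta(\psi)+\|\cL\psi\|\,\cE_\beta(\psi)^{\frac12}.
\ee
\end{lemma}

\begin{proof}
By \eqref{mu}, $\|D_t\psi\|^2\lesssim\cE_\beta$. The identity $H=A^*A$ applied to $\omega\psi$ gives
$$
\sum_{i=1}^2\|D_i(\omega\psi)\|^2=\|A(\omega\psi)\|^2+4\int\frac{\omega^2|\beta|^2}{\rho^4}|\psi|^2 .
$$
Since $\omega\le1$, $|\nabla\omega|\le\tau^{-1}$ and $\omega|\beta|\rho^{-2}\le\tau^{-1}$, the first bound follows.

Let $Y=(D_t+\mu)\psi$. By \eqref{factor},
$$
D_tY=-A^*A\psi+\cL\psi-V\psi+\mu D_t\psi+(\pa_t\mu)\psi,\qquad D_tA\psi=AY-\mu A\psi .
$$
Take the real $L^2$ products with $Y$ and with $A\psi$, and add. The terms $(A\psi,AY)$ cancel, so that
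$$
\frac12\frac d{dt}\left(\|Y\|^2+\|A\psi\|^2\right)=\big(\cL\psi-V\psi+\mu D_t\psi+(\pa_t\mu)\psi,Y\big)-\int({\rm Re}\,\mu)|A\psi|^2 .
$$
We conclude by \eqref{mu} and $\frac d{dt}(\tau^{-2}\|\psi\|^2)\lesssim\tau^{-1}\cE_\beta$.
\end{proof}

\subsection{The correctors}

The next lemma is proved in Appendix \ref{app:H}.\begin{lemma}[Inversion of $H$]\label{inv}
Let $f$ be a section with $|\pa_t^k\pa_x^\alpha f|\lesssim\la^{a-}\rho^{\frac12-|\alpha|}$ for all $x\in\RR^2$ and all $k,\alpha$. There is a section $v$ with
$$
Hv=f,\qquad|\pa_t^k\pa_x^\alpha v|\lesssim\la^{a-}\rho^{\frac52-|\alpha|}.
$$
\end{lemma}

The error $f_0$ of the bubble itself is too large for this lemma to be useful, and we invert it by hand.

\begin{lemma}[The first corrector]\label{first}
There is a section $v^0$ with $Hv^0=-f_0$ and
\be\label{firstest}
|\pa_t^k\pa_x^\alpha v^0|\lesssim\tau^{-2-k}|\beta|\,\rho^{1-|\alpha|}\log\frac{2\rho}{|\beta|}.
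\ee
\end{lemma}

\begin{proof}
The map $q(t,\cdot)$ is harmonic and $\pa_tq=z\dot\beta\sigma$. Hence
$$
f_0=D_t\pa_tq=z(\ddot\beta-\mu\dot\beta)\sigma .
$$
Let $r=|z|^2$ and $\hat v^0=zh(t,r)$. By \eqref{Dhat} and \eqref{factor} the equation becomes
$$
\frac{4\rho^4}{r}\,\pa_r\Big(\frac{r^2}{\rho^4}\pa_rh\Big)=\ddot\beta-\frac{2\bar\beta\dot\beta^2}{\rho^2},\qquad\rho^2=r+|\beta|^2 .
$$
It is solved by
\begin{gather*}
h=\frac14\left[\ddot\beta|\beta|^2G\Big(\frac r{|\beta|^2}\Big)-\frac{\dot\beta^2}{\beta}r\right],\\
G(0)=0,\qquad G'(y)=\frac{(1+y)^2}{y^2}\Big(\log(1+y)-\frac y{1+y}\Big).
\end{gather*}
The function $G$ is smooth on $[0,\infty)$, and $|G^{(k)}(y)|\lesssim(1+y)^{1-k}\log(2+y)$. Now \eqref{firstest} follows from \eqref{beta} and \eqref{symbols}.
\end{proof}

For $\ddot\beta=0$ this is, up to an element of the kernel of $H$, the first term of the self-similar expansion in \cite{RR}.

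\section{Construction of the approximate solution}\label{sec:approx}

From now on $q$ denotes the superposition
\be\label{defq}
q=\St\Bigg(\sum_{j=1}^J\chi\Big(\frac{|z_j|}{2\delta t_j}\Big)\frac{\beta_j(t_j)}{z_j}\Bigg).
\ee
It coincides on $\cC_j(2\delta)$ with the $j$th bubble of section \ref{sec:ground}, and it equals $p$ outside $\bigcup_j\cC_j(4\delta)$. Since $|\beta_j|/\rho_j\le\min(1,\la/\rho_j)$, the bounds \eqref{symbols} give
\be\label{qclass}
q-p\in S^\theta_{-\theta},\qquad f_0\in S^\theta_{-\theta}\qquad\mbox{for all }0\le\theta\le1,
\ee
and, with no loss,
\be\label{qsharp}
|\pa q|\lesssim\rho^{-1},\qquad|f_0|\lesssim\rho^{-2}.
\ee
We write $f\equiv g$ if $f=g$ on $\cK_3$.

\begin{proposition}[Approximate solution of infinite order]\label{approx}
There is a section $\phi\in S^1_1$ such that $\cW(\phi)$ is flat on $\cK_3$ and
\be\label{sharp}
|\phi|+\rho|\pa\phi|\lesssim\tau^{-2}\rho^2 .
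\ee
\end{proposition}

It matters that there is no factor $\la^{0-}$ in \eqref{sharp}, because this bound will enter a Gronwall exponent.

\subsection{Shielding of the bubbles}

Along a line, the derivatives of order at most two of a free wave are determined by five functions of time. These can be prescribed on all the lines at once. The proof is in Appendix \ref{app:jets}.

\begin{lemma}[Free waves with prescribed jets]\label{jets}
Let $a>0$. For $1\le j\le J$ and $|m|\le2$, let $\xi_{j,m}(t)$ be a complex valued function whose derivatives of all orders $k\geq0$ are $O(\la^{a-})$. There is a smooth solution of $\Box h=0$ in $\cK_4$, for small $t$, with $\pa^\alpha h=O(\la^{a-})$ for all $\alpha$ and
$$
\pa_{z_j}^mh=\xi_{j,m}(t_j),\qquad\pa_{\bar z_j}^mh=\xi_{j,-m}(t_j)\qquad\mbox{on }L_j,\quad0\le m\le2 .
$$
\end{lemma}

\begin{lemma}[The shielded wave]\label{outer}
Let $a>0$, and let $g\in S^a_1$ be $\RR^3$ valued. There is $w\in S^a_3$ with $\Box w\equiv g$.
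\end{lemma}

\begin{proof}
Let $g_j=\chi_jg$ for $j\geq2$, and $g_1=g-\sum_{j\geq2}g_j$. In the $j$th frame, $g_j$ satisfies everywhere
\be\label{gj}
|\pa_{t_j}^k\pa_{x_j}^\alpha g_j|\lesssim\la^{a-}\rho_j^{1-|\alpha|}.
\ee

\step1{The retarded solution}

Fix $j$, work in its frame and drop the index from the coordinates. Extend $g_j$ by zero to $t\le0$, and let $w_j$ be the retarded solution of $\Box w_j=g_j$. It is supported in $\cK_4$.

Since $\int_{|x|\le1}\rho_j^{-2}\lesssim|\log\la|$, \eqref{gj} gives $\|\pa_t^kg_j\|_{H^2}\lesssim\la^{a-}$ for all $k$. These norms tend to zero with $t$. We may therefore commute with $\pa_t^k$, and the energy inequality gives $\|\pa_t^kw_j\|_{H^3}\lesssim\la^{a-}$. From
\be\label{ell}
\Delta\pa_t^kw_j=\pa_t^{k+2}w_j-\pa_t^kg_j
\ee
we deduce that $w_j$ is smooth for $t>0$, and that for all $k$ and $0<\eta<1$
\be\label{holder}
\|\pa_t^kw_j\|_{\mathcal C^{2,1-\eta}}\lesssim\|\pa_t^kw_j\|_{H^4}\lesssim\la^{a-}.
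\ee

\step2{Higher derivatives}

We claim that for all $k$ and all $l\geq3$,
\be\label{high}
|\nabla^l\pa_t^kw_j|\lesssim\la^{a-}\rho_j^{3-l}.
\ee
Let $l\geq2$, and assume \eqref{high} for all $k$ at the orders $3,\dots,l$. Fix $x_0$ and let $R=\rho_j(x_0)/2$, so that $\rho_j\sim R$ on the disc $B(x_0,R)$. Let $Z$ be $\pa_t^kw_j$ minus its Taylor polynomial of degree two at $x_0$.

On this disc, $|Z|\lesssim\la^{a-}R^{3-\eta}$ by \eqref{holder}. By \eqref{gj}, \eqref{ell}, \eqref{holder} and the induction hypothesis,
$$
|\nabla^i\Delta Z|\lesssim\la^{a-}R^{1-i},\qquad1\le i\le l .
$$
The same holds for $i=0$, because $\Delta Z(x_0)=0$. The interior estimate for the Laplacian gives $|\nabla^{l+1}Z(x_0)|\lesssim\la^{a-}R^{2-l-\eta}$. As $\eta$ is arbitrary and $R\gtrsim\la^{c_2/c_1}$, this is \eqref{high} at the order $l+1$.

In particular, all the derivatives of $w_j$ are $O(\la^{a-})$ outside $\cC_j(\delta)$.

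\step3{Removing the jets}

Let $w'=\sum_jw_j$. By steps 1 and 2, the restrictions of $\pa_{z_j}^mw'$ and $\pa_{\bar z_j}^mw'$ to $L_j$, for $m\le2$, satisfy the assumptions of Lemma \ref{jets}. Let $h$ be the corresponding free wave, built componentwise. Since $w'$ is real, we may replace $h$ by its real part. Set $w=w'-h$.

In the $j$th frame, $w$, $\nabla w$, $\pa_z^2w$ and $\pa_{\bar z}^2w$ vanish on $L_j$. On this line we also have $\Delta w=\pa_t^2w-g=-g$. Hence
$$
|\pa_t^k\nabla^2w|\lesssim\la^{a-}|\beta_j|\quad\mbox{on }L_j .
$$
On $\cC_j(2\delta)$, the bound \eqref{high} holds for $w$. Taylor's formula, with \eqref{high} for $l=3$, extends it to $l=0,1,2$. It remains to multiply $w$ by a smooth function of $|x|/t$ equal to $1$ on $\cK_3$ and supported in $\cK_4$.
\end{proof}

\subsection{Proof of Proposition \ref{approx}}\mbox{}

\step1{Two error estimates}

Let $w\in S^a_3$. The difference $\cL\Pi w-\Pi\Box w$ is a sum of terms $\pa q\,\pa w$, $\pa^2q\,w$ and $(\pa q)^2w$, with coefficients smooth in $q$. By \eqref{qclass}, $\pa q\in S^{1/2}_{-3/2}\cap S^0_{-1}$ and $\pa^2q\in S^{1/2}_{-5/2}$. Hence
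\be\label{errlin}
\cL\Pi w-\Pi\Box w\in S^{a+1/2}_{1/2}.
\ee

Next let $\phi,\phi'\in S^{1/2}_{3/2}$ be sections with $\phi'-\phi\in S^a_c$. We claim that
\be\label{errnl}
\cB(\phi')-\cB(\phi)\in S^{a+1/2}_{c-1/2}.
\ee
Indeed, each term of \eqref{schem} is at least quadratic in $v$. It has total weight at least $-2$, if we give weight $-1$ to $D$ and to $\pa q$, and weight $-2$ to $f_0$. In the difference, one factor $v$ becomes $\phi'-\phi$, another one becomes $\phi$ or $\phi'$, and any further factor lies in $S^0_0$. This gives the class $S^{a+1/2}_{c+3/2-2}$.

\step2{The first approximation}

Let $v_j^0$ be given by Lemma \ref{first} in the $j$th frame, and let $v_0^{\rm in}=\sum_j\chi_jv_j^0$. By \eqref{firstest},
$$
v_0^{\rm in}\in S^1_1\cap S^{1/2}_{3/2}.
$$
The section $g=f_0+\cL v_0^{\rm in}$ equals $(D_{t_j}^2+V)v_j^0$ on $\cC_j(\delta)$. Outside these cones all its derivatives are $O(\la^{1-})$. Hence $g\in S^1_1$.

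Lemma \ref{outer} provides $w_0\in S^1_3$ with $\Box w_0\equiv-g$. Let $v_0=v_0^{\rm in}+\Pi w_0$. Then
$$
\cW(v_0)\equiv(\cL\Pi w_0-\Pi\Box w_0)+\cB(v_0)\in S^{3/2}_{1/2}+S^1_1\subset S^1_{1/2},
$$
by \eqref{errlin}, and by \eqref{errnl} with $\phi=0$ and $(a,c)=(\frac12,\frac32)$.

\step3{Induction}

Let $a_l=(l+1)/2$. Suppose that $v_i\in S^{a_i}_{5/2}$ have been constructed for $1\le i<l$, so that $\phi_l=v_0+\dots+v_{l-1}$ satisfies
\be\label{induc}
\cW(\phi_l)\equiv f_l\quad\mbox{for a section }f_l\in S^{a_l}_{1/2}.
\ee
This holds for $l=1$ by step 2.

In the $j$th frame, solve $Hv^{j}=-\chi_jf_l$ by Lemma \ref{inv}, and let $v^{\rm in}=\sum_j\chi_jv^{j}\in S^{a_l}_{5/2}$. The section $g=f_l+\cL v^{\rm in}$ equals $(D_{t_j}^2+V)v^{j}$ on $\cC_j(\delta)$. Hence $g\in S^{a_l}_{5/2}\subset S^{a_l}_1$. Take $w\in S^{a_l}_3$ with $\Box w\equiv-g$, and set $v_l=v^{\rm in}+\Pi w\in S^{a_l}_{5/2}$. Then
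$$
\cW(\phi_l+v_l)\equiv(\cL\Pi w-\Pi\Box w)+\cB(\phi_l+v_l)-\cB(\phi_l).
$$
By \eqref{errlin} and \eqref{errnl}, the right hand side is in $S^{a_l+1/2}_{1/2}$. This is \eqref{induc} for $l+1$.

\step4{Summation}

Each $v_l$ is defined on some interval $(0,T_l')$. Choose $T_l<T_l'/2$ decreasing to zero so fast that $\chi(t/T_l)v_l$ obeys the bounds \eqref{class}, for $c=\frac52$ and derivatives of order at most $l$, with the factor $2^{-l}\la^{a_l-1}$ in place of $\la^{a-}$. This is possible because derivatives of the cut off only cost powers of $t^{-1}$. Set
$$
\phi=v_0+\sum_{l\geq1}\chi(t/T_l)\,v_l .
$$
Then $\phi-\phi_l\in S^{a_l}_{5/2}$ for every $l\geq1$. Since $\cL$ maps $S^a_{5/2}$ to $S^a_{1/2}$, \eqref{errnl} and \eqref{induc} show that $\cW(\phi)$ obeys the bounds of $S^{a_l}_{1/2}$ on $\cK_3$ for every $l$. It is therefore flat there.

Finally $\phi-v_0^{\rm in}\in S^1_{5/2}$, so $\phi\in S^1_1$ and it suffices to check \eqref{sharp} for $v_0^{\rm in}$. For the function and its derivatives in $x_j$, this follows from \eqref{firstest} and $|\beta_j|\log(2\rho/|\beta_j|)\lesssim\rho$. The derivative in $t_j$ is $O(\la^{1-}\rho)$, which is smaller than required. This proves Proposition \ref{approx}.\qed

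\section{Energy estimates}\label{sec:energy}

\subsection{A time function adapted to all the bubbles}

\begin{lemma}\label{time}
There is a smooth function $s$ on $\{t_1>0,\dots,t_J>0\}$, homogeneous of degree one, such that
$$
s\sim\min_jt_j,\qquad ds=\sum_j\theta_j\,dt_j\quad\mbox{with}\quad\theta_j\geq0,\quad\sum_j\theta_j\sim1,
$$
and such that $s=t_j$ in a conical neighborhood of $L_j\cap\{t>0\}$ for each $j$.
\end{lemma}

\begin{proof}
On $L_j$ we have $t_k/t_j=\gamma_j\gamma_k(1-\ell_j\cdot\ell_k)>1$ for $k\neq j$. Choose $\delta_0>0$ so that all these ratios exceed $1+\delta_0$. Let $\varphi$ be smooth on $(0,\infty)$, with $\varphi(1)=1$, $\varphi'<0$ on $(0,1+\delta_0)$, and $\varphi=0$ on $[1+\delta_0,\infty)$. Define $s$ by
$$
\sum_j\varphi(t_j/s)=1 .
$$
The left hand side is nondecreasing in $s$, and has a positive derivative wherever it is positive. It vanishes at $s=\min t_j/(1+\delta_0)$, and it is at least $1$ at $s=\min t_j$. So $s$ is well defined, smooth and homogeneous, and it equals $t_j$ near $L_j$. Differentiation gives
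$$
\theta_j=\frac{s\,\varphi'(t_j/s)}{\sum_kt_k\varphi'(t_k/s)} .
$$
Only the indices with $s\le t_k<(1+\delta_0)s$ contribute, whence $\sum\theta_j\sim1$.
\end{proof}

Thus $ds$ is uniformly time-like, and the level sets $\Sigma_s$ are uniformly space-like graphs over $\RR^2$. On $\cK_4$ we have $s\sim t$ and $|\pa^2s|\lesssim s^{-1}$. In this section and in section \ref{sec:boot}, $\la$ and $\tau$ are evaluated at $s$, which by \eqref{dil} affects none of the previous bounds. We let
$$
\|f\|=\|f\|_{L^2(\Sigma_s,dx)},\qquad\|f\|_k=\sum_{|\alpha|\le k}\|\pa^\alpha f\|,
$$
where all space-time derivatives are included.

Let $\psi$ be a section, or a family of sections, supported in $\cK_4$. Its stress-energy tensor is
$$
\mathbf T_{\alpha\alpha'}=D_\alpha\psi\cdot D_{\alpha'}\psi-\tfrac12\mathbf m_{\alpha\alpha'}\langle D\psi,D\psi\rangle,
$$
with $\mathbf m$ the Minkowski metric. We define
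$$
\cE_0(\psi)=\int_{\Sigma_s}\mathbf T_{\alpha\alpha'}\,\pa^\alpha s\,\pa^{\alpha'}s\,\frac{dx}{\pa_ts}\sim\|D\psi\|^2 .
$$
We have $\pa^\alpha\mathbf T_{\alpha\alpha'}=D^\alpha D_\alpha\psi\cdot D_{\alpha'}\psi+D^\alpha\psi\cdot[D_\alpha,D_{\alpha'}]\psi$. The divergence theorem therefore gives
\be\label{standard}
\frac d{ds}\cE_0(\psi)\lesssim\frac{\cE_0(\psi)}s+\Big(\|D^\alpha D_\alpha\psi\|+\big\||\pa q|^2\psi\big\|\Big)\cE_0(\psi)^{\frac12}.
\ee

\subsection{The linearized flow}

Let $\cL_\phi=\cL+\cB'(\phi)$ be the linearization of $\cW$ at $\phi$. We call a section {\it admissible} if it is smooth, is supported in $\cK_4$ and vanishes for $s$ near $0$.

\begin{proposition}[Polynomial loss]\label{linear}
There is $s_0>0$ with the following property. For every $k\geq0$ there is $N_k$ such that for all $K\geq N_k$, all $s'\le s_0$ and every admissible $\e$,
\be\label{linest}
\sup_{s\le s'}\la^{N_k-K}\|\e\|_{k+1}\le C_k\sup_{s\le s'}\la^{-K}\|\cL_\phi\e\|_k .
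\ee
Moreover, for $k\geq1$ the quantity $e_k=\cE_0(D^k\e)^{\frac12}$ satisfies
\be\label{highest}
\begin{split}
&\frac{de_k}{ds}\le C_k\tau^{-1}e_k+C_k\la^{-N_k}\big(\|\e\|_k+\|\cL_\phi\e\|_k\big),\\
&\|\e\|_{k+1}\le C_k\big(e_k+\la^{-N_k}\|\e\|_k\big).
\end{split}
\ee
\end{proposition}

\begin{proof}
We use the following form of Gronwall's lemma. Suppose that $y$ vanishes near $0$, and that $y'\le C_*\tau^{-1}y+M\la^K$ with $K\geq C_*$. Since $\tau^{-1}=\la'/\la$, for $s\le1$ we get
\be\label{gronwall}
y(s)\le M\int_0^s\Big(\frac{\la(s)}{\la(s_1)}\Big)^{C_*}\la(s_1)^Kds_1\le M\la(s)^K .
\ee

\step1{The coefficients}

Let $\omega=\min(\rho/\tau,1)$. Since $\tau=o(t)$, we have $\omega=1$ outside $\bigcup_j\cC_j(\delta)$. Write $\cB'(\phi)\e=\mathbf a^\alpha D_\alpha\e+\mathbf c\,\e$. The bound $\phi\in S^1_1$ gives $|\phi|\lesssim\rho$ and $|D\phi|\lesssim1$. By \eqref{schem}, \eqref{qsharp} and \eqref{sharp},
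\be\label{coef}
\begin{split}
|\mathbf a|&\lesssim|\phi|\,\big(|\pa q|+|D\phi|\big)\lesssim\frac{|\phi|}\rho\lesssim\min(\tau^{-2}\rho,1)\le\frac\omega\tau,\\
|\mathbf c|&\lesssim|\phi|\,\big(|f_0|+|\pa q|^2\big)+|D\phi|\,\big(|\pa q|+|D\phi|\big)\lesssim\frac1{\tau^2}.
\end{split}
\ee

\step2{The lowest order energy}

The section $\chi_j\e$ is supported in $\cC_j(2\delta)$. There $s=t_j$, and $q$ is exactly the $j$th bubble. So Lemma \ref{one} applies to it in the $j$th frame, on the slices $\Sigma_s$. Set
$$
\cE=\sum_{j=1}^J\cE_{\beta_j}(\chi_j\e)+\cE_0(\chi_0\e)+\tau^{-2}\|\chi_0\e\|^2 .
$$
Since $\e=\sum_{j\geq0}\chi_j\e$, the first bound in \eqref{oneest} gives
\be\label{coercive}
\|\omega D\e\|+\tau^{-1}\|\e\|\lesssim\cE^{\frac12}.
\ee
For $0\le j\le J$,
$$
\cL(\chi_j\e)=\chi_j\big(\cL_\phi\e-\mathbf a^\alpha D_\alpha\e-\mathbf c\,\e\big)+2\pa^\alpha\chi_jD_\alpha\e+(\Box\chi_j)\e .
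$$
We have $|\pa\chi_j|\lesssim s^{-1}$ and $|\Box\chi_j|\lesssim s^{-2}$, and $\omega=1$ on the support of $\pa\chi_j$. By \eqref{coef} and \eqref{coercive},
$$
\|\cL(\chi_j\e)\|\lesssim\|\cL_\phi\e\|+\tau^{-1}\cE^{\frac12}.
$$
We now apply \eqref{oneest} for $j\geq1$. For $j=0$ we apply \eqref{standard}, noting that $\pa q$ is bounded on the support of $\chi_0$ by \eqref{qclass}. This yields
$$
\frac d{ds}\cE^{\frac12}\le C_*\tau^{-1}\cE^{\frac12}+C\|\cL_\phi\e\| .
$$
Since $\omega\gtrsim\la^{N}$ for some $N$, \eqref{gronwall} and \eqref{coercive} prove \eqref{linest} for $k=0$.

\step3{Higher derivatives}

Each derivative of $q$ and of $\phi$ is bounded by a negative power of $\la$. This gives the second line of \eqref{highest}. It also shows that $\psi=D^k\e$ satisfies
$$
D^\alpha D_\alpha\psi=D^k(\cL_\phi\e)-\mathbf a^\alpha D_\alpha\psi+O\Big(\la^{-N}\sum_{|\alpha|\le k}|\pa^\alpha\e|\Big)
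$$
for some $N$ depending on $k$. Indeed, commuting two covariant derivatives produces a term with neither of them, so that all commutators involve at most $k$ derivatives of $\e$. As $|\mathbf a|\lesssim\tau^{-1}$, \eqref{standard} gives the first line of \eqref{highest}. Finally \eqref{linest} follows by induction on $k$ from \eqref{highest} and \eqref{gronwall}, after increasing $N_k$.
\end{proof}

\section{Description of the singularity formation}\label{sec:proof}

\subsection{The exact solution in a cone}\label{sec:boot}

\begin{proposition}\label{exact}
There is a flat section $\e$, defined for $0<s\le s_0$ with $s_0$ small and supported in $\cK_3$, such that $\cW(\phi+\e)=0$ on $\cK_2$.
\end{proposition}

\begin{proof}
Let $\tilde\chi$ be a smooth function of $|x|/t$, equal to $1$ on $\cK_2$ and supported in $\cK_3$. By Proposition \ref{approx}, $F=-\tilde\chi\,\cW(\phi)$ is flat. Let $s_l\downarrow0$ and $F_l=\chi(s_l/s)F$. These sections are flat uniformly in $l$, and $F_l$ vanishes for $s\le s_l/2$. We solve
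\be\label{eqeps}
\cL_\phi\e=F_l-\cQ(\e),\qquad\cQ(\e)=\cB(\phi+\e)-\cB(\phi)-\cB'(\phi)\e,
\ee
with $\e=0$ for $s\le s_l/2$.

In an orthonormal frame of $q^\perp$, this is a semilinear wave system with smooth coefficients for $s>0$. It has a smooth solution, supported in $\cK_3$ by finite speed of propagation. The solution persists as long as $|\e|\le\frac14$ and $\pa\e$ stays bounded. All constants below are independent of $l$.

\step1{The nonlinear term}

Sobolev's inequality on $\Sigma_s$ gives $\|f\|_{L^\infty}\lesssim s^{-1}\|f\|_2$. The term $\cQ$ is at least quadratic in $(\e,\pa\e)$, and its coefficients and their derivatives are bounded by negative powers of $\la$. In each term of $\pa^\alpha\cQ$ with $|\alpha|\le k$, all the factors but one carry at most $[k/2]+1$ derivatives of $\e$. Hence, if $|\e|\le\frac14$ and $\|\e\|_{[k/2]+3}\lesssim1$,
\be\label{quad}
\|\cQ(\e)\|_k\le C_k\la^{-N_k'}\|\e\|_{[k/2]+3}\,\|\e\|_{k+1}
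\ee
for some $N_k'$.

\step2{The bootstrap}

Let $N=\max(N_4,N_4',1)$. Suppose that on $(0,s']$ we have $\|\e\|_5\lesssim\la^K$, for some $K\geq2N+1$. By \eqref{quad}, $\|\cL_\phi\e\|_4\lesssim\la^{2K-N}$. Then \eqref{linest} gives
\be\label{improve}
\|\e\|_5\lesssim\la^{2K-2N}\le\la^{K+1}.
\ee
Take first $K=2N+1$ and the bootstrap assumption $\|\e\|_5\le\la^K$. If $s_0$ is small, \eqref{improve} improves it to $\|\e\|_5\le\frac12\la^K$. By continuity, the solution exists up to $s_0$ and satisfies this bound. Repeated use of \eqref{improve} then shows that $\|\e\|_5\lesssim\la^K$ for every $K$.

\step3{Higher regularity}

Let $k\geq5$, and suppose that $\|\e\|_k\lesssim\la^K$ for every $K$. Since $[k/2]+3\le k$, \eqref{quad} and the second line of \eqref{highest} give
$$
\la^{-N_k}\|\cQ(\e)\|_k\lesssim e_k+\la^K .
$$
The first line of \eqref{highest} becomes $e_k'\le C\tau^{-1}e_k+C_K\la^K$, where $C$ can be taken independent of $K$. By \eqref{gronwall}, $\|\e\|_{k+1}\lesssim\la^K$ for every $K$.

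The solutions of \eqref{eqeps} are thus flat, uniformly in $l$. A subsequence converges, locally with all derivatives, to a flat section $\e$. The limit satisfies $\cW(\phi+\e)=(1-\tilde\chi)\cW(\phi)$, which vanishes on $\cK_2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $v=\phi+\e$, and let $u^{\rm in}$ be the corresponding map \eqref{defu}. For small $T$ it is a smooth wave map on $\cK_2\cap\{t\le T\}$. Since $v\in S^1_1$ and $|\pa q|\lesssim\rho^{-1}$,
\be\label{close}
|u^{\rm in}-q|+|\pa u^{\rm in}-\pa q|\lesssim\la^{1-}.
\ee

\step1{Extension outside the cone}

For $|x|\geq(1-\kappa)t$ we have $q=p$, and all the derivatives of $v$ are $O(\la^{1-})$. Let $\cW_p$ be the operator \eqref{defW} associated with the constant map $p$. It is a semilinear wave operator acting on $p^\perp$ valued functions.

Let $\vartheta$ be smooth, equal to $1$ on $[1,1+\kappa]$ and supported in $(1-\kappa,1+2\kappa)$. Set $\tilde v=\vartheta(|x|/t)v$. Then $\cW_p(\tilde v)$ vanishes for $t\le|x|\le(1+\kappa)t$, so that
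$$
g=\mathbf 1_{|x|\le t}\,\cW_p(\tilde v)
$$
is smooth. Both $\tilde v$ and $g$ extend smoothly by zero to $t=0$. We solve, from $t=T$ down to $t=0$,
$$
\cW_p(v^*)=g,\qquad(v^*,\pa_tv^*)|_{t=T}=(\tilde v,\pa_t\tilde v)|_{t=T}.
$$
As $T\to0$, the data tend to zero in $H^3\times H^2$ and the source tends to zero in $L^1_tH^2$. For small $T$, the local theory gives a smooth solution on $[0,T]\times\RR^2$. It is supported in $|x|\le3T$, and its $H^3\times H^2$ norm tends to zero with $T$.

The cone $\cK_1$ contains the future light cone of each of its points, and $g=\cW_p(\tilde v)$ on $\cK_1$. By uniqueness in domains of dependence, $v^*=\tilde v$ on $\cK_1$. In particular $v^*=v$ for $t\le|x|\le(1+\kappa)t$. Set $u^*=v^*+\sqrt{1-|v^*|^2}\,p$, and
$$
u=u^{\rm in}\ \mbox{ on }\cK_1,\qquad u=u^*\ \mbox{ for }|x|\geq t .
$$
The two definitions agree on the overlap, and $g=0$ for $|x|\geq t$. Hence $u$ is a smooth solution of \eqref{WM} on $(0,T]\times\RR^2$.

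\step2{Proof of \eqref{resolution}}

Since $u^*$ is smooth up to $t=0$, \eqref{close} gives
$$
\|\pa u(t)-\pa q(t)-\pa u^*(0)\|_{L^2}\to0 .
$$
It remains to freeze the parameters in $q$. Fix $t$ and $j$, and let $b=\beta_j(t/\gamma_j)$. On the slice of time $t$ we have $|z_j|\sim|x-\ell_jt|$ and $|t_j-t/\gamma_j|\lesssim|z_j|$.

In the region $|z_j|\le\tau$, \eqref{beta} gives $|\log(\beta_j(t_j)/b)|\lesssim|z_j|/\tau$. Together with \eqref{symbols} this yields
$$
|\nabla_{x_j}q-\nabla_{x_j}Q_{j,b}|+|\pa_{t_j}q|\lesssim\frac{|b|}{\tau\rho_j},\qquad\pa_{t_j}Q_{j,b}=0 .
$$
So $\pa q-\pa Q_{j,b}$ is $O(\la^{1-})$ in $L^2(|z_j|\le\tau)$. Moreover, $\pa Q_{j,b}$ is $O(\la^{1-})$ in $L^2(|z_j|\geq\tau)$, and $\pa q$ is $O(\la^{1-})$ in $L^2$ outside the union of the regions $|z_j|\le\tau$. These regions are disjoint, and \eqref{resolution} follows.

\step3{The focused energy and momentum}

The $j$th term in \eqref{resolution} concentrates at the scale $|\beta_j|=o(t)$ around the point $\ell_jt$ of the disc $|x|<t$. The terms of \eqref{resolution} are therefore asymptotically orthogonal in $L^2$. This gives \eqref{focus} and, by conservation of energy, the formula for $E(u)$. By step 1, $E(u^*)|_{t=0}\to0$ as $T\to0$. Theorem \ref{main} is proved.\qed

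\subsection{Proof of Corollary \ref{cor}}

Let $m>8\pi$ be the rest mass of $(E_0,P_0)$. In the rest frame of this vector, take two opposite nonzero velocities whose Lorentz factor is $m/8\pi$. In the original frame they become two distinct velocities $\ell_1,\ell_2$ with
$$
4\pi\gamma_1(1,\ell_1)+4\pi\gamma_2(1,\ell_2)=(E_0,P_0).
$$
Let $u$ be given by Theorem \ref{main} for these velocities. The solution $u(T-t,-x)$ has smooth data, blows up only at the point $(T,0)$, and focuses there the energy $E_0$ and the momentum $P_0$.\qed

\appendix

\section{Inversion of $H$}\label{app:H}

We prove Lemma \ref{inv}. Let $\langle y\rangle=(1+|y|^2)^{1/2}$ for $y\in\CC$.

\step1{A weighted Cauchy transform}

For an integer $m\geq0$, set
$$
\mathcal T_mg(y)=\frac1\pi\int_\CC\Big(\frac1{y-y'}+\mathbf 1_{|y'|>1}\sum_{0\le l<m}\frac{y^l}{y'^{\,l+1}}\Big)g(y')\,dy' .
$$
Suppose that $|g|\le\langle y\rangle^{m-3/2}$. For $|y'|>2\langle y\rangle$ the kernel is $O(\langle y\rangle^m|y'|^{-m-1})$, and this region contributes $O(\langle y\rangle^{m-1/2})$. In the region $|y'|\le2\langle y\rangle$, each term of the kernel contributes $O(\langle y\rangle^{m-1/2})$, because $m-\frac32>-2$ and $m-\frac52-l>-2$. Hence
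$$
\pa_{\bar y}\mathcal T_mg=g,\qquad|\mathcal T_mg|\lesssim\langle y\rangle^{m-\frac12}.
$$
By interior estimates on discs of radius $\langle y\rangle/2$, the operator $\mathcal T_m$ maps symbols of order $m-\frac32$ continuously to symbols of order $m-\frac12$. Its complex conjugate does the same for $\pa_y$.

\step2{Two integrations}

By \eqref{Dhat} and \eqref{factor}, the equation $Hv=f$ reads
$$
\pa_zg=-\tfrac14\rho^{-4}\hat f,\qquad\pa_{\bar z}\hat v=\rho^4g .
$$
Say that a function has order $c$ if its derivatives $\pa_t^k\pa_x^\alpha$ are $O(\la^{a-}\rho^{c-|\alpha|})$. By \eqref{sigma} and \eqref{symbols}, a section has order $c$ if and only if its coefficient on $\sigma$ has order $c+2$.

We use the variable $y=z/|\beta(t)|$, for which $\rho=|\beta|\langle y\rangle$. The time derivative at fixed $y$ is $\pa_t+(\log|\beta|)'\,x\cdot\nabla$. By \eqref{beta} it preserves the order, and it commutes with $\mathcal T_m$.

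The function $\rho^{-4}\hat f$ has order $-\frac32$, so the conjugate of $\mathcal T_0$ gives $g$ of order $-\frac12$. Then $\rho^4g$ has order $\frac72$, and $\mathcal T_5$ gives $\hat v$ of order $\frac92$. Hence $v$ has order $\frac52$.\qed

\section{Free waves with prescribed jets}\label{app:jets}

We prove Lemma \ref{jets}. Let $\mathcal F$ be the space of germs at $0^+$ of smooth functions whose derivatives of all orders $k\geq0$ are $O(\la^{a-})$. We extend them by zero to $t\le0$. The space $\mathcal F$ is stable under integration from $0$. By \eqref{dil} it is also stable under the dilations $\mathsf d_cf(t)=f(ct)$, $c>0$.

\step1{Reduction to a system with dilations}

We look for $h$ as a sum of plane waves,
$$
h=\sum_{k=1}^{5J}h_k(t+\mathbf e_k\cdot x),\qquad h_k\in\mathcal F,
$$
where the $\mathbf e_k$ are distinct unit vectors. Such a function solves $\Box h=0$ and has the required bounds on $\cK_4$. In the $j$th frame,
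$$
t+\mathbf e_k\cdot x=c_{jk}\big(t_j+{\rm Re}(\zeta_{jk}z_j)\big),\qquad c_{jk}=\gamma_j(1+\ell_j\cdot\mathbf e_k)>0,\qquad|\zeta_{jk}|=1 .
$$
For fixed $j$ the $\zeta_{jk}$ are distinct, because a Lorentz transformation maps distinct null directions to distinct null directions. On the $k$th plane wave, $\pa_{z_j}$ acts as $\frac12\zeta_{jk}\pa_{t_j}$ and $\pa_{\bar z_j}$ acts as $\frac12\zeta_{jk}^{-1}\pa_{t_j}$. It is therefore enough to solve
\be\label{system}
\sum_{k=1}^{5J}\zeta_{jk}^{\,m}\,\mathsf d_{c_{jk}}h_k=2^{|m|}\pa_t^{-|m|}\xi_{j,m},\qquad1\le j\le J,\quad|m|\le2,
\ee
where $\pa_t^{-1}$ is integration from $0$. This is a square system with coefficients in the commutative ring generated by the dilations. By Cramer's rule, it is solvable in $\mathcal F$ as soon as its determinant $\mathsf D$ is invertible on $\mathcal F$.

\step2{The determinant is not zero}

Expand $\mathsf D$ along the $J$ blocks of five rows:
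$$
\mathsf D=\sum_\pi d_\pi\,\mathsf d_{c(\pi)},\qquad c(\pi)=\prod_{k=1}^{5J}c_{\pi(k)k}.
$$
Here $\pi$ runs over the maps $\{1,\dots,5J\}\to\{1,\dots,J\}$ whose fibers all have five elements. Up to a factor of modulus one, $d_\pi$ is a product of Vandermonde determinants in the $\zeta_{jk}$. Hence $d_\pi\neq0$.

Let $\pi\neq\pi'$, and pick $k$ with $\pi(k)\neq\pi'(k)$. Since $\ell_{\pi(k)}\neq\ell_{\pi'(k)}$, the ratio
$$
\frac{1+\ell_{\pi(k)}\cdot\mathbf e}{1+\ell_{\pi'(k)}\cdot\mathbf e}
$$
is not constant on the unit circle. So $c(\pi)-c(\pi')$ is a nonzero real analytic function of $(\mathbf e_1,\dots,\mathbf e_{5J})$. We choose the directions outside the zero sets of these finitely many functions. The numbers $c(\pi)$ are then distinct.

\step3{Inversion}

Let $\pi_0$ maximize $c(\pi)$. Then
$$
\mathsf D=d_{\pi_0}\mathsf d_{c(\pi_0)}(1-\mathsf R),\qquad\mathsf R=\sum_ir_i\,\mathsf d_{\theta_i},
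$$
where the sum is finite and $\theta_i\le\theta$ for some $\theta<1$. Let $M=1+\sum|r_i|$. By \eqref{dil} there is $t_*>0$ such that $\la(\theta t)^{a/2}\le\la(t)^{a/2}/(2M)$ for $t<t_*$. Let $f\in\mathcal F$, $0<\eta\le a/2$ and $t<t_*$. Then
$$
|\pa_t^k\mathsf R^lf(t)|\le M^l\sup_{t'\le\theta^lt}|f^{(k)}(t')|\le C_{k,\eta}M^l\la(\theta^lt)^{a-\eta}\le C_{k,\eta}2^{-l}\la(t)^{a-\eta}.
$$
The Neumann series $\sum_l\mathsf R^lf$ thus converges to an element of $\mathcal F$. Hence $\mathsf D$ is invertible on $\mathcal F$, and Lemma \ref{jets} follows.\qed

\end{document}
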